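\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\title[Cylindrical tangent cones to special Lagrangians]{Uniqueness of special Lagrangian cylindrical tangent cones without exactness or Jacobi integrability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bfC}{\mathbf{C}}
\newcommand{\mfC}{\mathfrak{C}}
\newcommand{\mfH}{\mathfrak{H}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
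\newcommand{\cM}{\mathcal{M}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Cone}{\operatorname{Cone}}
\newcommand{\uu}{\langle u\rangle}

\begin{document}

\begin{abstract}
We prove that a multiplicity one tangent cone $\bR^k\times\bfC$ of a special Lagrangian current in a Calabi-Yau manifold is unique whenever $\bfC$ has smooth link and its harmonic functions of degree one are linear. The current need not be exact, $\bfC$ need not be Jacobi integrable, and the link need not be connected. The theorem covers the cylinders over the Harvey-Lawson cones of every dimension, and every union of two distinct planes.
\end{abstract}

\maketitle

\section{Introduction}

Any sequence of blow-ups of a minimal submanifold at a singular point has a subsequence converging to a minimal cone. It is a long-standing question whether different sequences can produce different tangent cones. They cannot when one of the cones has multiplicity one and smooth link. This was shown by Allard-Almgren \cite{AA} under an integrability hypothesis, and by Simon \cite{S83} in general.

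The next case is that of a multiplicity one cylinder $\mfC=\bR^k\times\bfC$, where $\bfC$ has smooth link. For hypersurfaces, uniqueness was proved by Simon \cite{S94} under conditions on the Jacobi fields of $\bfC$, and by Sz\'ekelyhidi \cite{Sz} for the product of a line with the Simons cone.

This paper concerns {\em special Lagrangian currents} in a Calabi-Yau $n$-fold with holomorphic volume form $\Omega$. These are the locally integral $n$-currents without boundary which are calibrated by ${\rm Re}\,\Omega$. They minimize volume and their tangent planes are Lagrangian \cite{HL}. Collins-Li \cite{CL} proved that a multiplicity one tangent cone $\bR^k\times\bfC\subset\bC^k\times\bC^m$ of such a current $N$, where $\bfC$ has smooth link, is unique under four hypotheses:
\begin{itemize}
\item[(a)] $N$ is an exact, multiplicity one current in $\bC^n$;
\item[(b)] the link of $\bfC$ is connected and $m\geq3$;
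\item[(c)] $\bfC$ is {\em Jacobi integrable}: its harmonic functions of degree two come from a family of special Lagrangian cones;
\item[(d)] $\bfC$ is {\em linearly rigid}: its harmonic functions of degree one are restrictions of linear functions on $\bC^m$.
\end{itemize}
Conditions (c) and (d) are both part of what is called integrability in \cite{CL}; see Definition~\ref{defn: rigid} below.

There have been several developments since. Ye \cite{Ye2} described the singular set of an exact current near $\mfC$ when $\bfC$ is stable in the sense of Joyce. Li \cite{Li} proved uniqueness for a class of Jacobi integrable cones in $\bC^3$ with immersed links, which includes two planes meeting along a line. Chen-Lien \cite{ChL} showed that (c) fails for the Harvey-Lawson cones
\[
\bfC^m_{HL}=\{|z_1|=\cdots=|z_m|,\ (\sqrt{-1})^{m+1}z_1\cdots z_m\in[0,\infty)\}
\]
when $m=8,9$, the two dimensions left open in \cite{CL}.

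Our main theorem says that (d) alone is enough.

\begin{thm}\label{thm: main1}
Let $N$ be a special Lagrangian current in a Calabi-Yau manifold and let $p\in{\rm supp}\,N$. Suppose that some tangent cone of $N$ at $p$ is $\mfC=\bR^k\times\bfC$ with multiplicity one, where $\bfC\subset\bC^m$, $m\geq2$, has smooth link and is linearly rigid. Then $\mfC$ is the only tangent cone of $N$ at $p$.
\end{thm}

\begin{cor}\label{cor: main}
A multiplicity one tangent cone of a special Lagrangian current in a Calabi-Yau $n$-fold is unique if it is
\begin{itemize}
\item[(i)] $\bR^{n-m}\times\bfC^m_{HL}$ for any $3\leq m\leq n$, or
\item[(ii)] a union of two distinct $n$-planes, meeting in a subspace of any dimension.
\end{itemize}
\end{cor}

In $\bC^3$, case (ii) follows from \cite{Li,S83}. We assume nothing about singular points of $N$ near $p$. Indeed a point with a cylindrical tangent cone can be an isolated singularity \cite{Ye1}.

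We also obtain rates of convergence.

\begin{thm}\label{thm: main2}
In the setting of Theorem~\ref{thm: main1}, there are $C,\alpha>0$ such that, in Darboux coordinates centered at $p$ and for all small $\rho$,
\[
d^H(\rho^{-1}N,\mfC;B_1)\leq C|\log\rho|^{-\alpha}.
\]
If $\bfC$ has connected link and is Jacobi integrable, the right hand side can be replaced by $C\rho^\alpha$.
\end{thm}

\begin{rk}
The power rate was known for exact currents when $m\geq5$ \cite{CL} or $\bfC$ is stable \cite{Ye2}. Theorem~\ref{thm: main2} settles the cases $m=3,4$ raised in \cite[Remark 1.5]{CL}. A power rate is false in general, as one sees by taking products of $\bR^k$ with the examples of \cite{ChL}.
\end{rk}

\begin{rk}
We do not know how to remove (d). For instance, Theorem~\ref{thm: main1} does not cover three or more planes through a common axis of positive dimension. Nor does it contain the non-cylindrical cases of \cite{Li}.
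\end{rk}

We describe the proof for $N\subset\bC^n$. Let $X$ be the position vector, let $R=|X|$, and put
\[
\cV(N)=\int_N(4-R^2)_+^3,\qquad \cR(N)^2=\int_N(4-R^2)_+^2\,|X^\perp|^2 .
\]
Both theorems follow from a \L ojasiewicz inequality
\begin{equation}\label{eq: introLoj}
|\cV(N)-\cV(\mfC)|\leq C\,\cR(N)^{1+\theta},\qquad\theta>0,
\end{equation}
which holds for every $N$ weakly close to $\mfC$.

On a Lagrangian, the component of $X$ in a complex subspace has constant tangential divergence. Suppose the components of $X$ in $\bC^k$ and $\bC^m$ are both nearly tangent to $N$. The first variation formula then lets us replace the weight in $\cV$ by one supported away from the axis, at the cost of a quadratic error. There $N$ is smooth, and Simon's inequality for the link of $\bfC$ gives \eqref{eq: introLoj}.

It remains to control the normal parts of these components by $\cR=\cR(N)$. We do this one complex line at a time. The normal part of $(z_1,0,\ldots,0)$ has length $|x_1\nabla y_1-y_1\nabla x_1|$, and linear functions are harmonic on $N$. If the link is connected and $k\geq1$, then $\mfC$ carries only $k+2m<2n$ independent harmonic functions of degree one. Hence some unit linear function has size $O(\cR)$ on $N$, and it can serve as $y_1$.

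The only linearly rigid cones with disconnected link are pairs of planes. For these the count fails, since the planes can be tilted apart by an angle $s\gg\cR$. Two difficulties then arise.
\begin{itemize}
\item[(i)] The two sheets of $N$ may be joined by necks, about which we know nothing. We find a Killing field whose flux through the necks has a sign, up to lower order terms. This bounds their capacity by $C\cR/s$. It follows that either $s^{n+1}\leq C\cR$, or there are no necks.
\item[(ii)] The error made on one line enters linearly into the estimates for the next. So we need a nearly sharp $L^1$ bound in addition to the $L^2$ bound.
\end{itemize}

Several ingredients come from earlier work. The use of the harmonic functions $y_i$ to exclude concentration at the axis is from \cite{CL}. Testing stationarity with the radial field of the cross-section, and combining this with the \L ojasiewicz inequality on slices, goes back to Simon \cite{S93,S95}. Normalized coordinate functions near a pair of planes were studied in Lagrangian mean curvature flow by Lotay-Schulze-Sz\'ekelyhidi \cite{LSS}. The principle that an obstruction to gluing yields a \L ojasiewicz type inequality underlies \cite{Sz} and \cite{Li}. Li obtains the obstruction from flux and period computations on Lawlor necks, whereas our argument uses no model for the necks.

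Section~\ref{sec: basic} collects basic facts, including the lemma which changes the weight. Section~\ref{sec: smooth} estimates linear functions and treats the smooth region. Section~\ref{sec: split} carries out the step for one complex line. Section~\ref{sec: decay} proves \eqref{eq: introLoj} and the main theorems.

\subsection{Notation}
\begin{itemize}
\item $\bC^n$ carries the standard $g_0,J,\omega$ and coordinates $z_i=x_i+\sqrt{-1}y_i$. We write $e_i=\partial/\partial x_i$ and $\lambda=\sum(x_idy_i-y_idx_i)$. Linear means real linear.
\item $\mfC=\bR^k\times\bfC$ with $n=k+m$, and $r$ is the length of the component of $X$ in $\bC^m$. The link $\Sigma$ of $\bfC$ is compact and embedded, but possibly disconnected.
\item We use the same letter for a varifold and its support. Integrals are taken against the Euclidean mass measure. $D$ and $\nabla$ are the ambient and tangential gradients. These, the projections $v^T,v^\perp$, the divergence $\dv_N$ and the mean curvature $H$ are all Euclidean.
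\item $d^H(K_1,K_2;B)$ is the least $h$ such that $K_1\cap B$ lies within distance $h$ of $K_2$, and $K_2\cap B$ lies within distance $h$ of $K_1$.
\item We mostly work along a sequence $N_j$ and omit the index $j$. Inequalities are asserted for large $j$, with constants $C,c>0$ independent of $j$.
\end{itemize}

\section{Basic Results}\label{sec: basic}

\subsection{Harmonic functions of degree one}

Let $\mfH_\mu(\Sigma)$ be the kernel of $\Delta_\Sigma+\mu$. The function $r^\gamma f$ is harmonic on $\bfC\setminus\{0\}$ exactly when $f\in\mfH_{\gamma(\gamma+m-2)}(\Sigma)$.

\begin{defn}\label{defn: rigid}
The cone $\bfC$ is {\bf linearly rigid} if every element of $\mfH_{m-1}(\Sigma)$ is the restriction of a linear function on $\bC^m$. It is {\bf Jacobi integrable} if it lies in a smooth family of special Lagrangian cones whose normal variations at $\bfC$ are all the fields $J\nabla(r^2f)$ with $f\in\mfH_{2m}(\Sigma)$.
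\end{defn}

The plane $\bR^m$ is Jacobi integrable, through the family $e^{\sqrt{-1}S}\bR^m$ with $S$ real, symmetric and trace free.

\begin{lem}\label{lem: span}
If $\bfC$ is not a plane, then its real span is $\bC^m$. If $\Sigma$ is disconnected, then $\bfC$ is linearly rigid if and only if it is a union of two transverse planes.
\end{lem}
\begin{proof}
Suppose $Jv\neq0$ is orthogonal to $\bfC$. Then $v$ is everywhere tangent to $\bfC\setminus\{0\}$, so $\bfC$ is invariant under translation along $v$. It is therefore smooth at $0$, and so is a plane.

The linear functions restrict to each component of $\Sigma$ as a space of dimension at least $m$, with equality only if the cone over that component is a plane. Extended by zero, these restrictions lie in $\mfH_{m-1}(\Sigma)$. Linear rigidity gives $\dim\mfH_{m-1}(\Sigma)\leq2m$, so a disconnected link consists of two disjoint great spheres. The converse is clear.
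\end{proof}

Theorem~\ref{thm: main1} therefore implies Corollary~\ref{cor: main}. For (i), the link of $\bfC^m_{HL}$ has $\dim\mfH_{m-1}=2m$ for every $m\geq3$ by \cite[Lemma 2.8]{CL}. For (ii), in suitable unitary coordinates the cone is the product of $\bR^k$ with two transverse special Lagrangian planes in $\bC^m$. Here $m\geq2$, since $\bC$ contains only one special Lagrangian line through $0$.

For $\mfC'=\bR^a\times\bfC$, let $\cH(\mfC')$ be the space of harmonic functions on $\mfC'\cap\{r>0\}$ which are homogeneous of degree one and bounded on $\{R=1\}$.

\begin{lem}\label{lem: liouville}
Suppose $\bfC$ is linearly rigid. If $\Sigma$ is connected, then $\dim\cH(\mfC')\leq a+2m$. Otherwise every element of $\cH(\mfC')$ is linear on each of the two planes of $\mfC'$.
\end{lem}
\begin{proof}
The operator $\cL=\Delta-R\partial_R$ is symmetric for the weight $e^{-R^2/2}$. The weighted $L^2$ space has an orthogonal basis of functions
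\[
\Psi=P(x)\,r^\gamma f\,L_p^{(\gamma+m/2-1)}(r^2/2),\qquad \cL\Psi=-(\deg P+\gamma+2p)\Psi .
\]
Here $P$ is a Hermite polynomial, $L_p$ is a Laguerre polynomial, $\gamma\geq0$ and $f\in\mfH_{\gamma(\gamma+m-2)}(\Sigma)$.

Let $\chi_\tau$ be a fixed smooth function of $\log r/\log\tau$, equal to $0$ for $r<\tau^2$ and to $1$ for $r>\tau$. For $h\in\cH(\mfC')$ we have $(\cL+1)h=0$, and so
\[
\int_{\mfC'}h\,(\cL+1)(\chi_\tau\Psi)\,e^{-R^2/2}=0.
\]
Since $m\geq2$, both $\int_\bfC|\cL\chi_\tau|$ and $\int_\bfC r^{\epsilon-1}|\nabla\chi_\tau|$ tend to zero with $\tau$, for any $\epsilon>0$. For $r<1$ and some $\epsilon>0$, the functions $h$, $\Psi$ and $r^{1-\epsilon}\partial_r\Psi$ are bounded by a polynomial in $x$. Letting $\tau\to0$, we see that $h$ is orthogonal to $\Psi$ unless $\deg P+\gamma+2p=1$. So $h$ is a combination of the functions $x_if$ with $f$ locally constant and the functions $rf$ with $f\in\mfH_{m-1}(\Sigma)$.
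\end{proof}

\subsection{Stationary Lagrangian varifolds}

\begin{defn}
An {\bf approximating sequence} consists of integral $n$-varifolds $N_j$ in $B_3\subset\bC^n$ and positive numbers $\kappa_j\to0$ such that
\begin{itemize}
\item almost every tangent plane of $N_j$ is Lagrangian for $\omega$;
\item $N_j$ is stationary for a smooth metric $g_j$ with $\|g_j-g_0\|_{C^{10}(B_3)}\leq\kappa_j$;
\item $N_j$ converges as varifolds to $\mfC$ with multiplicity one.
\end{itemize}
\end{defn}

Fix such a sequence. The Lagrangian condition gives $(Jv)^T=J(v^\perp)$ for every vector $v$. Let $X_E$ be the component of $X$ in a complex subspace $E$, and let $\lambda_E$ be the Liouville form of $E$. Then
\begin{equation}\label{eq: lag}
\dv_NX_E=\dim_\bC E,\qquad |X_E^\perp|=\big|\lambda_E|_N\big|,\qquad J(e_i^\perp)=\nabla y_i .
\end{equation}
The first identity holds because the projection onto $E$ commutes with $J$, and so has the same trace on a Lagrangian plane as on its orthogonal complement.

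Comparing the first variations for $g_j$ and $g_0$ gives
\begin{equation}\label{eq: fv}
\Big|\int_N\dv_NV\Big|\leq C\kappa\int_N(|V|+|DV|)
\end{equation}
for compactly supported vector fields $V$ which are $C^1$ near $N$. If $u$ is linear, the choice $V=F\,Du$ yields
\begin{equation}\label{eq: harm}
\Big|\int_N\nabla F\cdot\nabla u\Big|\leq C\kappa|Du|\int_N(|F|+|DF|).
\end{equation}

We use the following standard facts \cite{All,MS,SBook}. They are local, and their constants are uniform for our metrics.
\begin{itemize}
\item A small ball of radius $s$ centered on $N$ has mass at least $cs^n$. In particular $N_j\to\mfC$ locally in Hausdorff distance.
\item For compactly supported $C^1$ functions we have the Sobolev inequality $\|F\|_{L^{n/(n-1)}(N)}\leq C\int_N(|\nabla F|+|F|)$.
\item For linear $u$ the function $|u|+C\kappa|Du|R^2$ is $g_j$-convex. So for $U'\Subset U$ the mean value inequality gives
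\begin{equation}\label{eq: mv}
\sup_{N\cap U'}|u|\leq C\Big(\int_{N\cap U}|u|+\kappa|Du|\Big).
\end{equation}
\item Where the limit is smooth and of multiplicity one, Allard's theorem and elliptic regularity give graphical convergence in $C^8_{loc}$. On compact subsets of that region $\|H\|_{C^6}\leq C\kappa$.
\end{itemize}

\subsection{Changing the weight}

Let $\bC^n=E_1\oplus\cdots\oplus E_b$ be an orthogonal decomposition into complex subspaces of dimensions $n_i\geq1$. Write $X=\sum X_i$ and $s_i=|X_i|$, and set
\[
\cN=\sum_i|X_i^\perp|.
\]
A {\em weight} is a compactly supported smooth function $\psi$ of $s_1^2,\ldots,s_b^2$. Its gradient is a combination of the $X_i$. Thus
\begin{equation}\label{eq: weight}
|(D\psi)^\perp|\leq2|\psi|_1\,\cN,
\end{equation}
where $|\psi|_1$ is the $C^1$ norm in the variables $s_i^2$.

\begin{lem}\label{lem: transport}
Let $O\subset[0,\infty)^b$ be connected and relatively open, and suppose that $U=\{X:(s_1,\ldots,s_b)\in O\}$ lies in $B_2$. Let $a_i\in\{0,1\}$, and let $\psi$ be a fixed weight supported in $U$ with
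\[
\int_O\psi\,\prod_is_i^{n_i+a_i-1}\,ds=0.
\]
Then for every function $F$ which is $C^1$ near $N\cap U$,
\begin{equation}\label{eq: tr1}
\Big|\int_N\psi F\Big|\leq C\int_{N\cap U}\Big(\sum_i|X_i\cdot DF-a_iF|+(|F|+|DF|)(\cN+\kappa)\Big).
\end{equation}
If all the $a_i$ vanish, then also
\begin{equation}\label{eq: tr2}
\Big|\int_N\psi\Big|\leq C\Big(\int_{N\cap U}\cN^2+\kappa\Big).
\end{equation}
\end{lem}
\begin{proof}
Regard $\psi$ as a function on $\prod\bR^{n_i+a_i}$ invariant under $\prod O(n_i+a_i)$. This group permutes transitively the components of the open set corresponding to $O$, so $\psi$ has integral zero on each of them. Hence $\psi$ is the divergence of a smooth vector field with compact support in that set. By averaging we may take the field to be equivariant.

The $i$-th block of an equivariant field is an invariant function $h_i$ times the $i$-th block of the position vector. Restricting to a product of lines shows that $h_i$ is smooth and even in each of $s_1,\ldots,s_b$. So $h_i$ is a weight, by Whitney's theorem on even functions \cite{Wh}. Back on $\bC^n$ we have $\psi=\sum_i\big((n_i+a_i)h_i+X_i\cdot Dh_i\big)$. By \eqref{eq: lag},
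\[
\dv_N\Big(F\sum_ih_iX_i\Big)=\psi F+\sum_ih_i(X_i\cdot DF-a_iF)-\sum_iX_i^\perp\cdot D(Fh_i).
\]
Now \eqref{eq: fv} gives \eqref{eq: tr1}. When $F=1$ the last sum is $O(\cN^2)$ by \eqref{eq: weight}, and this gives \eqref{eq: tr2}.
\end{proof}

\section{Linear Functions and the Smooth Region}\label{sec: smooth}

Fix $0\leq l\leq k$ and put $d=n-l$. We use the decomposition $\bC^n=\bC^l\times\bC^d$, with coordinates $(z,w)$ and $X=Z+W$. The first factor is omitted if $l=0$. Then $\mfC=\bR^l\times\mfC'$ with $\mfC'=\bR^{k-l}\times\bfC$. Set
\[
\cN=\cN_l=|Z^\perp|+|W^\perp|,\qquad A(\rho)=A_l(\rho)=\big\{|z|<\rho,\ \big||w|-1\big|<\rho\big\}.
\]
In this section and the next we fix $\rho\in(0,\frac12]$ and assume that, for some numbers $\delta=\delta_j\to0$,
\begin{equation}\label{eq: H}
\int_{N\cap A(\rho)}\cN\leq C\delta,\qquad\kappa\leq\delta^2.
\end{equation}

We write $A'$ for $A(\rho')$, where $\rho'\in(\rho/2,\rho)$ is arbitrary. A statement about $A'$ is asserted for every such $\rho'$, with constants depending on $\rho'$. The letter $\zeta$ denotes a weight supported in $A(\rho)$ with $0\leq\zeta\leq1$ and $\zeta=1$ on $A'$. For a linear function $u$ we put
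\[
\|u\|=\|u\|_{L^2(N\cap A(\rho/2))},\qquad\uu=(u^2+\delta^2)^{1/2}.
\]

\begin{lem}\label{lem: doubling}
Suppose $F\geq0$ is $C^1$ near $N\cap A'$, and that on $N\cap A'$ it satisfies $F+|DF|\leq C$ and $|Z\cdot DF|+|W\cdot DF-F|\leq\delta$. Then
\begin{equation}\label{eq: doubling}
\int_{N\cap A'}F\leq C\Big(\int_{N\cap A(\rho/2)}F+\delta\Big).
\end{equation}
If $u$ is a linear function of $w$ alone, or of $z$ alone, then
\begin{equation}\label{eq: sup}
\sup_{N\cap A'}|u|+\|\nabla u\|_{L^2(N\cap A')}\leq C(\|u\|+\delta|Du|).
\end{equation}
\end{lem}
\begin{proof}
Take $(a_1,a_2)=(0,1)$. Choose a weight $\psi'$ supported in $A(\rho/2)$ so that $\psi=\zeta-\psi'$ satisfies the integral condition of Lemma~\ref{lem: transport}. Then \eqref{eq: tr1} gives \eqref{eq: doubling}. The same argument applies with $Z$ and $W$ exchanged.

For \eqref{eq: sup} we may assume $|Du|=1$. The supremum is bounded by applying \eqref{eq: doubling} to $F=\uu$ and then using \eqref{eq: mv}. The gradient bound follows from \eqref{eq: harm} with $F=\zeta^2u$.
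\end{proof}

\begin{lem}\label{lem: limit}
Let $u=u_j$ be linear functions of $w$ with $\|u\|\leq C$ and $\delta|Du|\to0$. Along a subsequence, $u|_N$ converges in $C^1_{loc}$ on $\mfC\cap A(\rho)\cap\{r>0\}$ to a function $\bar u(w)$ with $\bar u\in\cH(\mfC')$. The $L^2$ inner products over $A(\rho/2)$ of such sequences converge to those of their limits.
\end{lem}
\begin{proof}
By \eqref{eq: sup}, $u$ is uniformly bounded on $N\cap A'$. Away from the axis $\Delta_Nu=H\cdot Du\to0$, so a subsequence converges there to a harmonic function $\bar u$. The quantities
\[
Z\cdot\nabla u=-Z^\perp\cdot Du,\qquad W\cdot\nabla u-u=-W^\perp\cdot Du
\]
tend to zero in $L^1$ by \eqref{eq: H}. So $\bar u$ is independent of $z$ and homogeneous of degree one in $w$. The last claim holds because $u$ is bounded and the mass of $N\cap A'\cap\{r<\tau\}$ is at most $C\tau^m$ for large $j$.
\end{proof}

The next result is the \L ojasiewicz inequality in a region free of singularities. Note that Lemma~\ref{lem: doubling} uses only the part of $N$ in $A(\rho)$, and applies equally to an open and closed subset of that part.

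\begin{prop}\label{prop: smooth}
Let $\bfC_0\subset\bC^d$ be a special Lagrangian cone with smooth, connected link $\Sigma_0$. There is $\theta_0=\theta_0(\Sigma_0)\in(0,1]$ with the following property. Assume \eqref{eq: H}, and let $M=M_j$ be open and closed subsets of $N\cap A(\rho)$ which converge in $A(\rho)$ to $\bR^l\times\bfC_0$ with multiplicity one. Then every fixed weight $\psi$ supported in $A(\rho)$ satisfies
\[
\Big|\int_M\psi-\int_{\bR^l\times\bfC_0}\psi\Big|\leq C\delta^{1+\theta_0}.
\]
If $\bfC_0$ is Jacobi integrable, then we can take $\theta_0=1$.
\end{prop}
\begin{proof}
The limit is smooth in $A(\rho)$, so the convergence is in $C^8_{loc}$. Write $z=x+\sqrt{-1}y\in\bC^l$. All $C^i$ norms on $M$ are taken over $A'$.

{\bf Step 1.} We show that, after rotations in $U(l)$ tending to the identity, $\|y\|_{C^5}\leq C\delta$. Such rotations do not change $\psi$, $\cN$ or $A(\rho)$.

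Choose a real matrix $B$ so that each component $u$ of $y-Bx$ is orthogonal to $x_1,\ldots,x_l$ in $L^2(M\cap A(\rho/2))$. Then $B\to0$. Suppose $\|u\|/\delta\to\infty$ along a subsequence. By \eqref{eq: sup} and the argument of Lemma~\ref{lem: limit}, $u/\|u\|$ subconverges to a non-zero harmonic function $\bar u$, orthogonal to the $x_i$, with
\[
Z\cdot\nabla\bar u=\bar u,\qquad W\cdot\nabla\bar u=0.
\]
Since $\bar u$ is smooth at $x=0$, it has the form $\sum c_ix_i$ with functions $c_i$ on $\Sigma_0$. These are harmonic, hence constant, which contradicts the orthogonality.

Thus $\|u\|\leq C\delta$. By \eqref{eq: sup} and interior estimates, $\|y-Bx\|_{C^5}\leq C\delta$. Now \eqref{eq: lag} gives
\[
|Z^\perp|=\Big|\sum_{i,a}(B_{ia}-B_{ai})x_i\nabla x_a\Big|+O(\delta),
\]
so $|B-B^t|\leq C\delta$ by \eqref{eq: H}. We may therefore take $B$ symmetric, and rotate by $\exp(-\sqrt{-1}\arctan B)$.

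{\bf Step 2.} We compare $M$ with a cylinder. By Step 1 and \eqref{eq: lag}, $\|e_i^\perp\|_{C^4}\leq C\delta$ for $i\leq l$. The form $\lambda|_M$ is closed and dual to $J(X^\perp)$, and its divergence is $H\cdot JX$. So \eqref{eq: H} and interior estimates for $d+d^*$ give $\|X^\perp\|_{C^4}\leq C\delta$.

Write $M$ as the graph of a normal field $v=(\sqrt{-1}y,v')$ over $\bR^l\times\bfC_0$. The fields $\partial_{x_i}v$ and $v-R\partial_Rv$ are normal to $\bR^l\times\bfC_0$. Their components normal to $M$ are $-e_i^\perp$ and $X^\perp$. The projection between the two normal bundles is uniformly invertible, so both fields are $O(\delta)$ in $C^4$. Integrating in $x$ and in $|w|$ gives
\[
\|v-v_0\|_{C^4}\leq C\delta,\qquad v_0(x,w):=\big(0,\,|w|\,v'(0,w/|w|)\big).
\]
The graph of $v_0$ is $\bR^l\times\Cone(\Gamma)$, where $\Gamma\subset S^{2d-1}$ converges to $\Sigma_0$ in $C^4$. Comparison with $M$ shows that
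\begin{equation}\label{eq: Gamma}
\|H_\Gamma\|_{C^1}+\|\lambda|_\Gamma\|_{C^1}\leq C\delta,
\end{equation}
where $H_\Gamma$ is the mean curvature in the sphere.

Let $I(a)$ be the integral of $\psi$ over the graph of $v_0+a(v-v_0)$. Then $|I''|\leq C\delta^2$ on $[0,1]$. Since $D\psi$ is tangent to $\bR^l\times\Cone(\Gamma)$, only the mean curvature contributes to $I'(0)$, and so $|I'(0)|\leq C\delta^2$. Hence
\[
\int_M\psi=I(0)+O(\delta^2)=\frac{\Vol(\Gamma)}{\Vol(\Sigma_0)}\int_{\bR^l\times\bfC_0}\psi+O(\delta^2).
\]

{\bf Step 3.} Simon's inequality \cite[Theorem 3]{S83} provides $\theta_0\in(0,1]$ such that
\[
|\Vol(\Gamma)-\Vol(\Sigma_0)|\leq C\|H_\Gamma\|_{L^2}^{1+\theta_0}
\]
for all $\Gamma$ which are $C^{2,1/2}$ close to the minimal submanifold $\Sigma_0$. With \eqref{eq: Gamma} this proves the first claim.

Suppose now that $\bfC_0$ is Jacobi integrable. Parametrize submanifolds near $\Sigma_0$ by normal fields $\nu$, and regard $\cP(\nu)=(H_\Gamma,\lambda|_\Gamma)$ as a smooth map from $C^{2,1/2}$ to $C^{0,1/2}$. The first component of $\cP'(0)$ is elliptic. So $\cP'(0)$ has finite dimensional kernel and is bounded below on a closed complement of it.

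The kernel of the second component consists of the fields $J\nabla(|w|^2f)$, where $f$ is a function on $\Sigma_0$. On such a field the first component is $J\nabla(\Delta_{\Sigma_0}+2d)f$. So the kernel of $\cP'(0)$ corresponds to $f\in\mfH_{2d}(\Sigma_0)\oplus\bR$. It is therefore the tangent space of the manifold $\cM\subset\cP^{-1}(0)$ formed by the links of the integrating family and their images under multiplication by unit complex numbers near $1$.

Write $\nu=\nu_0+\nu_1$ with $\nu_0\in\cM$ and $\nu_1$ in the complement, both small. Then
\[
\|\nu_1\|_{C^{2,1/2}}\leq C\|\cP(\nu)-\cP(\nu_0)\|_{C^{0,1/2}}\leq C\delta.
\]
The points of $\cM$ are critical for the volume, and so all have volume $\Vol(\Sigma_0)$. It follows that $|\Vol(\Gamma)-\Vol(\Sigma_0)|\leq C\delta^2$.
\end{proof}

\section{Splitting off a Complex Line}\label{sec: split}

We keep the notation of Section~\ref{sec: smooth}. Let $Y$ be the component of $X$ in the $(l+1)$-st coordinate line, so that
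\begin{equation}\label{eq: Y}
|Y^\perp|=|x_{l+1}\nabla y_{l+1}-y_{l+1}\nabla x_{l+1}|.
\end{equation}

\begin{prop}\label{prop: split}
Suppose that $\bfC$ is linearly rigid and not a plane, that $l<k$, and that \eqref{eq: H} holds. After passing to a subsequence and moving each $N_j$ by an element of $U(d)$, we still have $N_j\to\mfC$, and one of the following holds.
\begin{itemize}
\item[(i)] $\int_{N\cap A(\rho/2)}|Y^\perp|^2\leq C\delta^2$.
\item[(ii)] $\bfC$ is a pair of planes, and
\[
\int_{N\cap A(\rho/2)}|Y^\perp|\leq C\delta|\log\delta|,\qquad\int_{N\cap A(\rho/2)}|Y^\perp|^2\leq C\delta^{1+\frac1{n+1}}.
\]
\item[(iii)] $\bfC$ is a pair of planes, and $N\cap A(\rho/2)$ is the disjoint union of two open and closed subsets. Each converges with multiplicity one to one of the planes of $\mfC$.
\end{itemize}
\end{prop}

The proof occupies the rest of this section.

\subsection{A dimension count}

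Suppose $u=u_j$ are linear functions of $w$ with $|Du|=1$ and $\|u\|\to0$. A subsequence converges to a linear function which vanishes on $\mfC'$. By Lemma~\ref{lem: span} the limit is a combination of $y_{l+1},\ldots,y_k$. An element of $O(k-l)$, which is a symmetry of $\mfC$, takes it to $y_{l+1}$. Moving $N_j$ by elements of $U(d)$ converging to this symmetry, we can arrange that
\begin{equation}\label{eq: move}
u_j=y_{l+1}\quad\text{and}\quad N_j\to\mfC.
\end{equation}

Let $\sigma$ be the minimum of $\|u\|$ over linear functions of $w$ with $|Du|=1$. If $\sigma\leq C\delta$ along a subsequence, we apply \eqref{eq: move} to a minimizer. Then (i) follows from \eqref{eq: sup} and \eqref{eq: Y}.

From now on assume that $\sigma/\delta\to\infty$. Then Lemma~\ref{lem: limit} applies to every sequence of linear functions of $w$ with $\|u\|\leq C$. Applying it to an orthonormal basis for $\|\cdot\|$ shows that
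\[
\dim\cH(\mfC')\geq2d>(k-l)+2m.
\]
By Lemmas~\ref{lem: span} and~\ref{lem: liouville}, $\bfC$ is a pair of planes. Moreover $\mfC'=\Pi_+\cup\Pi_-$ for Lagrangian planes $\Pi_\pm\subset\bC^d$, and each limit $\bar u$ is a pair of linear functions $\bar u_\pm$ on $\Pi_\pm$.

\subsection{Coordinates adapted to the two sheets}

Fix points $p_\pm\in\{0\}\times\Pi_\pm$ with $|w|=r=1$, and points $p^j_\pm\in N_j$ converging to them. Let $\Pi^j_\pm$ be the projection to $\bC^d$ of the linear space
\[
T_{p^j_\pm}N_j\cap\{x_1=\cdots=x_l=0\}.
\]
The symplectic form of $\bC^l$ vanishes on this space. So $\Pi^j_\pm$ is a Lagrangian plane, and it converges to $\Pi_\pm$. The restriction of a linear function $u(w)$ to $\Pi_\pm^j$ is read off from the derivative of $u|_N$ at $p^j_\pm$. Hence, for any convergent sequence in Lemma~\ref{lem: limit},
\begin{equation}\label{eq: base}
u_j|_{\Pi_\pm^j}\longrightarrow\bar u_\pm.
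\end{equation}
If $\|u_j\|=1$ then $(\bar u_+,\bar u_-)\neq0$. It follows that all linear functions of $w$ satisfy
\begin{equation}\label{eq: norm}
\|u\|\leq C\big(\big|u|_{\Pi^j_+}\big|+\big|u|_{\Pi^j_-}\big|\big).
\end{equation}

Two Lagrangian planes can be diagonalized simultaneously. So there are unitary coordinates $w_1,\ldots,w_d$ and angles $|\vartheta_1|\leq\cdots\leq|\vartheta_d|\leq\pi/4$, all depending on $j$, with
\[
\Pi^j_\pm=e^{\pm\sqrt{-1}\vartheta_1}\bR\times\cdots\times e^{\pm\sqrt{-1}\vartheta_d}\bR .
\]
Put $s=|\vartheta_1|$. Since $\Pi_+\cap\Pi_-\neq0$, we have $s\to0$. By \eqref{eq: norm}, $\sigma\leq\|{\rm Im}\,w_1\|\leq Cs$, and so $\delta/s\to0$. Define
\[
\xi_i=\frac{{\rm Re}\,w_i}{\cos\vartheta_i},\qquad\eta_i=\frac{{\rm Im}\,w_i}{\sin\vartheta_i},\qquad q=\frac{\xi\cdot\eta}{|\xi|^2}.
\]
On $\Pi^j_\pm$ we have $\eta=\pm\xi$ and $|\xi|=|w|$. By Hausdorff convergence, \eqref{eq: norm} and \eqref{eq: sup},
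\begin{equation}\label{eq: qbounds}
|\xi|\geq\tfrac14,\qquad|\xi|+|\eta|+|q|\leq C,\qquad|Dq|\leq C/s\qquad\text{on }N\cap A'.
\end{equation}
Applying \eqref{eq: base} to $\eta_i\mp\xi_i$ shows that
\begin{equation}\label{eq: qlimit}
q|_N\to\pm1\quad\text{locally uniformly on }(\bR^l\times\Pi_\pm)\cap A(\rho)\cap\{r>0\}.
\end{equation}
Thus $q$ distinguishes the two sheets. It is homogeneous of degree zero in $w$.

\subsection{The capacity of the necks}

\begin{lem}\label{lem: capacity}
We have $\displaystyle\int_{N\cap A'\cap\{|q|<2/3\}}(1+|\nabla q|^2)\leq C\delta/s$.
\end{lem}
\begin{proof}
The field $K=\sum(\xi_iD\eta_i-\eta_iD\xi_i)$ rotates each coordinate $w_i$ with constant angular speed $(\sin\vartheta_i\cos\vartheta_i)^{-1}$. So $\dv_NK=0$, $K$ is orthogonal to $Z$ and $W$, and $|K|+|DK|\leq C/s$. Differentiating $q$ gives
\[
|\xi|^2\nabla q=K^T+2\sum_i(\eta_i-q\xi_i)\nabla\xi_i .
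\]
The last sum is bounded, by \eqref{eq: qbounds}. Hence $K\cdot\nabla q\geq c|\nabla q|^2-C$ on $N\cap A'$.

Fix $\rho'<\rho''<\rho$. Let $\psi\geq0$ be a weight supported in $A(\rho'')$, and let $f$ be a smooth function with $|f|\leq1$ and $0\leq f'\leq1$. Since $K\cdot D\psi=0$, the field $V=\psi f(q)K$ has
\[
\dv_NV=\psi f'(q)\,K\cdot\nabla q-f(q)\,K\cdot(D\psi)^\perp.
\]
Also $|V|+|DV|\leq C|\psi|_1s^{-2}$, and $\kappa s^{-2}\leq\delta/s$. So \eqref{eq: fv}, \eqref{eq: weight} and \eqref{eq: H} give
\begin{equation}\label{eq: flux}
\int_N\psi f'(q)|\nabla q|^2\leq C\int_N\psi f'(q)+C|\psi|_1\frac\delta s.
\end{equation}

We remove the first term on the right by De Giorgi's iteration. For $i\geq0$ let $v_i$ be the mass of
\[
S_i=N\cap A\big(\rho'+2^{-i}(\rho''-\rho')\big)\cap\big\{|q|<\tfrac34+2^{-i-3}\big\}.
\]
By \eqref{eq: flux}, $\int_{S_{i+1}}|\nabla q|^2\leq C2^i(v_i+\delta/s)$. Take a product of a weight and a function of $q$ which equals $1$ on $S_{i+2}$, vanishes on $N\setminus S_{i+1}$, and has tangential gradient at most $C2^i(1+|\nabla q|)$. The Sobolev inequality for this function gives
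\[
v_{i+2}^{\,1-1/n}\leq C4^i(v_i+\delta/s),
\]
with $C$ independent of $i$ and $j$.

By \eqref{eq: qlimit}, $v_0\to0$ as $j\to\infty$. Fix a large $j$ and suppose that $v_i>\delta/s$ for all $i$. Then $v_{i+2}\leq(2C4^iv_i)^{n/(n-1)}$ for all $i$. As $v_0$ is small this forces $v_{2i}\to0$, a contradiction. So some $v_i$ is at most $\delta/s$, and therefore so is the mass of $N\cap A'\cap\{|q|<3/4\}$. Since $\rho'$ was arbitrary, another application of \eqref{eq: flux} completes the proof.
\end{proof}

\subsection{The height over each sheet}

Fix a smooth function $\chi_0:\bR\to[0,1]$ equal to $0$ on $(-\infty,-\frac12]$ and to $1$ on $[0,\infty)$. Put
\[
\chi_\pm=\chi_0(\pm q),\qquad u_\pm={\rm Im}\big(e^{\mp\sqrt{-1}\vartheta_1}w_1\big)=\sin\vartheta_1\cos\vartheta_1\,(\eta_1\mp\xi_1).
\]
Then $|Du_\pm|=1$, $u_\pm$ vanishes on $\Pi_\pm^j$, and $\langle u_\pm\rangle\leq Cs$ on $N\cap A'$. The two signs are treated alike, so we write $\chi=\chi_+$ and $u=u_+$.

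Let $G$ be the product of $\zeta$ with a function of $q$ which equals $1$ for $|q|\leq\frac12$ and is supported in $|q|<\frac23$. The function $F=G^2u$ has $|DF|\leq C$ on $N$. So \eqref{eq: harm} and Lemma~\ref{lem: capacity} give
\[
\int_NG^2|\nabla u|^2\leq4\int_Nu^2|\nabla G|^2+C\kappa\leq Cs\delta.
\]
Now $\nabla\chi$ is supported where $|q|\leq\frac12$. By the Cauchy-Schwarz inequality and Lemma~\ref{lem: capacity},
\begin{equation}\label{eq: source}
\int_{N\cap A'}|\nabla\chi|\,\big(|\nabla u|+\uu\big)\leq C\delta.
\end{equation}

\begin{lem}\label{lem: L1}
We have $\int_{N\cap A'}\chi\uu\leq C\delta$.
\end{lem}
\begin{proof}
Let $\mu=\int_{N\cap A(\rho/2)}\chi\uu$. The function $\chi\uu$ satisfies the hypotheses of Lemma~\ref{lem: doubling}, since $\uu|D\chi|\leq C$. So it suffices to show that $\mu\leq C\delta$. Suppose instead that $\mu/\delta\to\infty$ along a subsequence. Then $\int_{N\cap A'}\chi\uu\leq C\mu$.

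Let $P=(\bR^l\times\Pi_+)\cap A(\rho)$. On compact subsets of $\{r>0\}$ and for large $j$, $\chi$ equals $1$ on the sheet over $P$ and $0$ on the other sheet. By interior estimates and the argument of Lemma~\ref{lem: limit}, $u/\mu$ subconverges in $C^1_{loc}(P\cap\{r>0\})$. The limit $\bar u$ is independent of $z$ and homogeneous of degree one in $w$. By Fatou's lemma $\bar u\in L^1(P\cap A')$. Since $u$ vanishes on $\Pi_+^j$, the derivative of $\bar u$ at $p_+$ is zero.

We claim that for each fixed $\varphi\in C_c^\infty(A(\rho))$,
\begin{equation}\label{eq: weak}
\begin{gathered}
\Big|\int_N\chi u\,\dv_ND\varphi\Big|\leq C_\varphi\delta,\\
\int_N\chi\uu\,\dv_ND\varphi\geq-C_\varphi\delta\quad\text{if }\varphi\geq0.
\end{gathered}
\end{equation}
Indeed, by \eqref{eq: fv} and \eqref{eq: source}, the two integrals differ by $O(\delta)$ from
\[
-\int_N\chi\nabla u\cdot\nabla\varphi\qquad\text{and}\qquad-\int_N\chi\frac{u}{\uu}\nabla u\cdot\nabla\varphi.
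\]
Apply \eqref{eq: harm} with $F=\chi\varphi$ and with $F=\chi\varphi u/\uu$. In both cases $\kappa|DF|\leq C_\varphi\delta$. Using \eqref{eq: source} again, the first expression is $O(\delta)$ and the second is $\int_N\chi\varphi\,\delta^2\uu^{-3}|\nabla u|^2+O(\delta)$. This proves \eqref{eq: weak}.

Next we exclude concentration at the axis. Let $\Phi\geq0$ be smooth, with $\Phi(a)=2-a$ on $[0,1]$ and $\Phi=0$ on $[4,\infty)$. Take $\varphi=\zeta\tau^2\Phi(r^2/\tau^2)$. By \eqref{eq: lag} we have $\dv_ND(r^2)=2m$. Hence on the support of $\zeta$,
\[
\dv_ND\varphi\leq-2m\zeta\mathbf 1_{\{r<\tau\}}+C\mathbf 1_{\{\tau\leq r\leq2\tau\}}+C\tau,
\]
with $C$ independent of $\tau$. The second inequality in \eqref{eq: weak} gives
\[
\limsup_{j\to\infty}\frac1\mu\int_{N\cap A'\cap\{r<\tau\}}\chi\uu\leq C\tau+C\int_{P\cap\,{\rm supp}\,\zeta\,\cap\{r\leq2\tau\}}|\bar u|,
\]
and the right hand side tends to zero with $\tau$.

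It follows that $\int_{P\cap A(\rho/2)}|\bar u|=1$. It also follows that we can pass to the limit in the first inequality in \eqref{eq: weak}, so $\bar u$ is harmonic on all of $P$. A harmonic function of degree one on an annulus in $\Pi_+$ is linear. As its derivative at $p_+$ vanishes, $\bar u=0$. This is a contradiction.
\end{proof}

\begin{lem}\label{lem: grad}
We have
\[
\int_{N\cap A'}\chi(u^2+|\nabla u|^2)\leq Cs\delta,\qquad\int_{N\cap A'}\chi(|u|+|\nabla u|)\leq C\delta|\log\delta|.
\]
\end{lem}
\begin{proof}
The terms without derivatives are controlled by Lemma~\ref{lem: L1} and the bound $|u|\leq Cs$. Taking $F=\zeta^2\chi u$ in \eqref{eq: harm} and using \eqref{eq: source}, we get
\[
\int_N\zeta^2\chi|\nabla u|^2\leq C\int_N\big(\chi u^2|\nabla\zeta|^2+\zeta^2|u||\nabla\chi||\nabla u|\big)+C\kappa\leq Cs\delta.
\]

For the $L^1$ bound we use a slowly growing test function, as in the theory of equations with measure data \cite{BG}. Put
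\[
\Lambda=|\log\delta|,\qquad I=\int_N\zeta^2\chi\frac{|\nabla u|^2}{\uu}.
\]
By Lemma~\ref{lem: L1}, $\int_N\zeta\chi|\nabla u|\leq C(I\delta)^{1/2}$. The function $\operatorname{arsinh}(u/\delta)$ is bounded by $C\Lambda$ and has gradient $Du/\uu$. So \eqref{eq: harm} with $F=\zeta^2\chi\operatorname{arsinh}(u/\delta)$ gives
\[
I\leq C\Lambda\int_N\big(\zeta\chi|\nabla u|+\zeta^2|\nabla\chi||\nabla u|\big)+C\Lambda\frac\kappa\delta\leq C\Lambda(I\delta)^{1/2}+C\Lambda\delta.
\]
Hence $I\leq C\Lambda^2\delta$, and $\int_N\zeta\chi|\nabla u|\leq C\Lambda\delta$.
\end{proof}

\begin{proof}[End of the proof of Proposition~\ref{prop: split}]
Suppose that along a subsequence $q$ has no zero on $N\cap A(\rho/2)$. Then the parts where $q>0$ and $q<0$ are open and closed, and \eqref{eq: qlimit} gives (iii).

Otherwise $q$ vanishes at a point of $N\cap A(\rho/2)$ for all large $j$. By \eqref{eq: qbounds} and $|D\eta|\leq C/s$, we have $|q|<\frac12$ on the ball of radius $cs$ about that point. The lower mass bound and Lemma~\ref{lem: capacity} give $cs^n\leq C\delta/s$. That is,
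\[
s\leq C\delta^{\frac1{n+1}}.
\]
Apply \eqref{eq: move} to ${\rm Im}\,w_1$, so that $w_1$ becomes the $(l+1)$-st coordinate. The right hand side of \eqref{eq: Y} is unchanged when this coordinate is multiplied by a unit complex number. So $|Y^\perp|\leq2(|u_\pm|+|\nabla u_\pm|)$ for either sign. Since $\chi_++\chi_-\geq1$, Lemma~\ref{lem: grad} gives (ii).
\end{proof}

\section{Decay Estimates}\label{sec: decay}

We can now prove the \L ojasiewicz inequality. If $\bfC$ is a plane we take $k=0$ and $\bfC=\mfC$.

\begin{prop}\label{prop: loj}
Suppose $\bfC$ is linearly rigid. Let $\theta=\theta_0(\Sigma)$ if $\Sigma$ is connected, and let $\theta=\frac1{n+2}$ otherwise. Then along every approximating sequence,
\[
|\cV(N)-\cV(\mfC)|\leq C\big(\cR(N)+\kappa^{1/2}\big)^{1+\theta}.
\]
\end{prop}
\begin{proof}
It suffices to show that every approximating sequence has a subsequence on which the estimate holds. Both sides are invariant under unitary motions of $N$. Put $\delta=\cR(N)+\kappa^{1/2}$, which tends to zero by varifold convergence. For $0\leq l\leq k$ set
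\[
(\delta_l,\epsilon)=\begin{cases}(\delta,\ \delta^2)&\text{if $\Sigma$ is connected},\\ (\delta|\log\delta|^l,\ \delta^{1+\frac1{n+2}})&\text{otherwise}.\end{cases}
\]
Let $\rho_l=\frac12\,8^{-l}$, so that $A_{l+1}(\rho_{l+1})\subset A_l(\rho_l/2)$. Fix weights $\psi_l$ for the decomposition $\bC^l\times\bC^{n-l}$, supported in $A_l(\rho_l/2)$, with $\int_\mfC\psi_l=\cV(\mfC)$.

\medskip
{\bf Statement $I(l)$.} After passing to a subsequence and applying unitary motions, $N_j\to\mfC$ and
\[
\int_{N\cap A_l(\rho_l)}\cN_l\leq C\delta_l,\qquad\int_{N\cap A_l(\rho_l)}\cN_l^2+\Big|\cV(N)-\int_N\psi_l\Big|\leq C\epsilon.
\]

For $l=0$ we have $\cN_0=|X^\perp|$, and the bounds on $\cN_0$ follow from the definition of $\cR$. Put
\[
\phi(R)=(4-R^2)_+^3-\psi_0,\qquad h(R)=\int_0^1\phi(aR)a^{n-1}\,da.
\]
Then $nh+Rh'=\phi$. By the normalization of $\psi_0$, $h$ vanishes for $R\geq2$, and $|h'|\leq CR(4-R^2)_+^2$. Since $\dv_N(hX)=\phi-h'|X^\perp|^2/R$, \eqref{eq: fv} gives $|\int_N\phi|\leq C\delta^2$. So $I(0)$ holds.

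Suppose $I(l)$ holds with $l<k$. Apply Proposition~\ref{prop: split} with $\rho_l$ and $\delta_l$ in place of $\rho$ and $\delta$. The motions it uses do not affect $I(l)$.

In case (iii), apply Proposition~\ref{prop: smooth} in $A_l(\rho_l/2)$ to each of the two pieces, with $\bfC_0=\Pi_\pm$. Planes are Jacobi integrable, so
\[
\Big|\int_N\psi_l-\cV(\mfC)\Big|\leq C\delta_l^2\leq C\epsilon,
\]
and the proof is complete.

In cases (i) and (ii) we have
\[
\int_{N\cap A_l(\rho_l/2)}|Y^\perp|\leq C\delta_{l+1},\qquad\int_{N\cap A_l(\rho_l/2)}|Y^\perp|^2\leq C\epsilon.
\]
Since $\cN_{l+1}\leq\cN_l+2|Y^\perp|$, the bounds on $\cN_{l+1}$ follow. The function $\psi_l-\psi_{l+1}$ is a weight for $\bC^l\times\bC\times\bC^{n-l-1}$, supported in $A_l(\rho_l/2)$. Its integral over $\mfC$ is zero. As $\mfC$ is a product of cones in these factors, this is the integral condition of Lemma~\ref{lem: transport}. So \eqref{eq: tr2} gives $|\int_N(\psi_l-\psi_{l+1})|\leq C\epsilon$, and $I(l+1)$ holds.

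We may therefore assume $I(k)$. The cone $\mfC$ is smooth in $A_k(\rho_k)$. So for large $j$ the set $N\cap A_k(\rho_k/2)$ splits into open and closed pieces, one for each component of $\Sigma$. Proposition~\ref{prop: smooth}, applied to each piece, gives $|\int_N\psi_k-\cV(\mfC)|\leq C\delta^{1+\theta}$. Together with $I(k)$ this is the desired estimate.
\end{proof}

The main theorems follow by the usual integration argument, as in \cite{S83}.

\begin{proof}[Proof of Theorem~\ref{thm: main1}]
Choose Darboux coordinates centered at $p$ in which the metric at $0$ is $g_0$, and put $N_t=e^tN$. For large $t$, $N_t$ is Lagrangian in $B_3$, has bounded mass there, and is stationary for a metric within $Ce^{-t}$ of $g_0$ in $C^{10}$. Because $N$ is calibrated, convergence of its rescalings as currents implies convergence as varifolds. The calibration also orients each tangent cone, so a tangent cone is determined by its mass measure.

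For $F\in C^1_c(B_3)$, \eqref{eq: fv} with $V=FX$ gives
\begin{equation}\label{eq: ddt}
\frac d{dt}\int_{N_t}F=\int_{N_t}(nF+X\cdot DF)=\int_{N_t}X^\perp\cdot DF+O(e^{-t}\|F\|_{C^1}).
\end{equation}
In particular $\frac d{dt}\cV(N_t)=-6\cR(N_t)^2+O(e^{-t})$. Set
\[
\delta(t)=\cR(N_t)+e^{-t/2},\qquad\cE(t)=\cV(N_t)-\cV(\mfC)+C_1e^{-t}.
\]
For $C_1$ large we have $\cE'\leq-\frac12\delta^2$. Since $\mfC$ is a tangent cone, $\cE$ is positive and decreases to zero.

Define
\[
\mathbf d(N,N')=\sup\Big\{\Big|\int_NF-\int_{N'}F\Big|:F\in C_c^1(B_1),\ |DF|\leq1\Big\}.
\]
We claim that there are $\epsilon_0,T,C>0$ such that
\begin{equation}\label{eq: lojt}
\cE(t)\leq C\delta(t)^{1+\theta}\quad\text{whenever }t\geq T\text{ and }\mathbf d(N_t,\mfC)\leq\epsilon_0.
\end{equation}
If not, there are $t_j\to\infty$ with $\mathbf d(N_{t_j},\mfC)\to0$ and $\cE(t_j)/\delta(t_j)^{1+\theta}\to\infty$. Every subsequential limit of $N_{t_j}$ is a cone which agrees with $\mfC$ in $B_1$, and so equals $\mfC$. Thus $N_{t_j}$ is an approximating sequence, and Proposition~\ref{prop: loj} gives a contradiction.

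Let $\beta=\theta/(1+\theta)$. Where \eqref{eq: lojt} applies we have $-(\cE^\beta)'\geq c\delta$. If it applies on $[t_1,t_2]$, then \eqref{eq: ddt} gives
\begin{equation}\label{eq: length}
\mathbf d(N_{t_1},N_{t_2})\leq C\int_{t_1}^{t_2}\delta\,dt\leq C_2\,\cE(t_1)^\beta.
\end{equation}
Choose $t_0\geq T$ with $\mathbf d(N_{t_0},\mfC)+C_2\cE(t_0)^\beta<\epsilon_0$. By continuity and \eqref{eq: length}, $\mathbf d(N_t,\mfC)<\epsilon_0$ for all $t\geq t_0$. So \eqref{eq: length} holds for all $t_2\geq t_1\geq t_0$. Let $t_2\to\infty$ along a sequence for which $N_{t_2}\to\mfC$. We obtain
\begin{equation}\label{eq: final}
\mathbf d(N_t,\mfC)\leq C_2\,\cE(t)^\beta\qquad\text{for }t\geq t_0.
\end{equation}
The right hand side tends to zero, so every tangent cone equals $\mfC$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: main2}]
For $t\geq t_0$ we have $\cE'\leq-c\,\cE^{2/(1+\theta)}$. If $\theta<1$, then $\cE\leq Ct^{-(1+\theta)/(1-\theta)}$. If $\theta=1$, then $\cE\leq Ce^{-ct}$. By Proposition~\ref{prop: smooth} we can take $\theta=1$ when $\Sigma$ is connected and $\bfC$ is Jacobi integrable.

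Suppose a point of $B_{1/2}$ lies on one of $N_t$ and $\mfC$, at distance at least $h$ from the other, where $h\leq\frac14$. Test with a bump function of height comparable to $h$, supported in the ball of radius $h$ about that point. The lower mass bound gives $ch^{n+1}\leq\mathbf d(N_t,\mfC)$. So by \eqref{eq: final},
\[
d^H(N_t,\mfC;B_{1/2})\leq C\,\cE(t)^{\beta/(n+1)}
\]
for large $t$. Taking $e^{-t}=2\rho$ and dilating by $2$ gives both estimates.
\end{proof}

\begin{rk}
For special Lagrangian currents in all of $\bC^n$, both theorems also hold for tangent cones at infinity, with the rates $(\log\rho)^{-\alpha}$ and $\rho^{-\alpha}$ as $\rho\to\infty$. The proofs are the same, with $N_t=e^{-t}N$ and $\cE(t)=\cV(\mfC)-\cV(N_t)+e^{-t}$.
\end{rk}

\end{document}
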